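\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}

\title{Maps with a cycle of given multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Per_n(\la)$ be the closure of the set of degree $d$ maps that have a cycle of exact period $n$ and multiplier $\la$. We show that, for $d\ge 4$, this hypersurface is irreducible for every $n$ and every $\la\in\C$, both in the space of polynomials and in the space of rational maps.
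\end{abstract}

\maketitle

\section{Introduction}

Multipliers of periodic orbits are basic invariants of a holomorphic map, and their level sets cut parameter spaces into algebraic families. Milnor \cite{Mil92,Mil93,Mil09} studied these families $\Per_n(\la)$ for cubic polynomials and for quadratic rational maps, where they are curves. In higher degrees they are hypersurfaces. The first global question about such a family is whether it is irreducible.

Most of the earlier work concerns the multiplier $0$. Milnor asked whether the curve of cubic polynomials with a critical point of period $n$ is connected \cite[Question 5.3]{Mil09}, and Arfeux and Kiwi \cite{AK} proved that it is. Buff, Epstein and Koch \cite{BEK} treated cubic polynomials and quadratic rational maps with a prefixed critical point. If the multiplier is left free, then one obtains dynatomic varieties. For quadratic polynomials these are irreducible by \cite{Bou,Mor,LS,BT}. However, the irreducibility of a variety does not pass to the individual fibers of a function on it. Nor can one expect all multipliers to behave like $\la=0$, since the multiplier of a repelling cycle has critical points already in the quadratic family \cite{BG}. We know of no earlier irreducibility theorem that covers all periods and all multipliers.

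Let us recall a related construction. In their study of symmetric cubic polynomials, Blokh, Oversteegen, Selinger, Timorin and Vejandla \cite{BOSTV} take a slice of the parameter space and show that the B\"ottcher coordinate of the escaping cocritical point is a proper map on the escape locus of this slice. Thus the parameter can be steered from the dynamical plane. The outcome is then read off from the position of periodic orbits relative to the cuts through the critical points. This scheme goes back to Douady and Hubbard \cite{DH}.

We use a similar scheme for the slice $\Per_n(\la)$. If all but one of the critical points escape fast, then the remaining one has to stay close to the cycle, since otherwise the multiplier would be large. As a consequence, the B\"ottcher coordinates of the escaping critical values define a proper map, whatever $\la$ is. We then lead one critical value around one point of the cycle, which changes one letter in the itinerary of the cycle. Such loops were used by Blanchard, Devaney and Keen \cite{BDK} and, for dynatomic curves, in \cite{LS,BT}. Motions of critical values in the basin of infinity were studied by DeMarco and Pilgrim \cite{DP}. The plan of reaching a distinguished end by successive changes of the itinerary is that of \cite{AK}. Two further arguments are needed to carry it out for an arbitrary multiplier. One is a maximum principle that provides a starting point on every component. The other shows that enough letter changes are possible without leaving the region where the B\"ottcher coordinates are proper.

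In this article we prove that, \emph{for all $d\ge4$, $n\ge1$ and $\la\in\C$, the hypersurface $\Per_n(\la)$ is irreducible in the space of degree $d$ polynomials} (Theorem \ref{t:main}) \emph{and in the space of degree $d$ rational maps} (Theorem \ref{t:rat}). The same then holds in the corresponding moduli spaces. Our method requires two escaping critical points, and we do not settle the question in degrees below $4$.

\section{Notation and preliminaries}

We use standard facts of complex dynamics \cite{Mil06}, conformal geometry \cite{Ahl} and potential theory \cite{Ran}. Fix $d\ge4$, $n\ge1$ and $\la\in\C$. Constants in $O(\cdot)$ do not depend on the polynomial as long as it stays in the curve or sequence under consideration.

Let $\Pc_d\cong\C^{d-1}$ be the space of monic centered polynomials of degree $d$. For $f\in\Pc_d$, let $G=G_f$ be the Green function of the filled Julia set $K(f)$, and let $B_f$ be the B\"ottcher coordinate. Call $G(z)$ the \emph{level} of $z$. The function $G$ is continuous in $(f,z)$ and satisfies $G\circ f=d\cdot G$. The map $B_f$ is defined and univalent above the highest critical level. The set $\{G\le t\}$ is full and has capacity $e^t$. Its components are called \emph{$t$-pieces}, cf. \cite{BH2}. Each $t$-piece maps onto a $dt$-piece. A level $t>0$ is \emph{regular} if no iterated preimage of a critical point, including the point itself, lies on it. In this case the $t$-pieces are smooth closed disks that move continuously with $f$.

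Let $c_1,\dots,c_{d-1}$ be the critical points of $f$, let $v_i=f(c_i)$, and set $T=\max|v_i|$. The map $(f,c_1,\dots,c_{d-1})\mapsto(v_1,\dots,v_{d-1})$ is finite. The following estimates are standard, see \cite{BH1} and \cite[Section 2]{DP}. For $T\ge1$, the coefficient of $z^k$ in $f$ is $O(T^{(d-k)/d})$, and there is a constant $C$ such that
\begin{equation}\label{e:green}
\begin{aligned}
G(z)&=\log|z|+O(1) &&\text{if } |z|\ge CT^{1/d},\\
G(z)&\le\tfrac1d\log T+O(1) &&\text{otherwise.}
\end{aligned}
\end{equation}
In particular, polynomials with bounded critical levels form a bounded set.

Let $\mu$ be the equilibrium measure of $K(f)$. If $D$ is a component of $\{G<t\}$, then $\mu(D)=\deg(f|_D)\,\mu(f(D))/d$. Write $r(D,x)$ for the conformal radius of $D$ at $x$.

\begin{lemma}\label{l:mod}
Let $0<t'<t$, and let $D'\subset D$ be components of $\{G<t'\}$ and $\{G<t\}$. Then the modulus of $D\sm\ol{D'}$ is at least $(t-t')/(2\pi\mu(D))$.
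\end{lemma}

\begin{proof}
The function $(\max(G,t')-t')/(t-t')$ equals $0$ on $D'$ and $1$ on $\partial D$. The flux of $\nabla G$ through the part of any level set lying in $D$ is $2\pi\mu(D)$. Hence the Dirichlet integral of this function over $D$ is $2\pi\mu(D)/(t-t')$. Now apply the Dirichlet principle.
\end{proof}

Consider pairs $(f,x)$, where $f\in\Pc_d$ and $x=(x_i)_{i\in\Z/n}$ satisfies $f(x_i)=x_{i+1}$. Set $\rho=\prod f'(x_i)$. Let $X^\flat$ be the variety of pairs with $\rho=\la$. Let $X$ be the variety of such pairs equipped with a list $c_1,\dots,c_{d-1}$ of the critical points. Put
\[
h_0=2\log^+|\la|+1,\qquad h_1=dh_0 .
\]

\begin{lemma}\label{l:near}
If $(f,x)\in X^\flat$, then the $h_0$-piece of some $x_i$ contains a critical point.
\end{lemma}

\begin{proof}
Otherwise $f^n$ maps the component $D'\ni x_0$ of $\{G<h_0/d^n\}$ univalently onto the component $D\ni x_0$ of $\{G<h_0\}$. By Lemma \ref{l:mod} and the Gr\"otzsch inequality,
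$|\la|=r(D,x_0)/r(D',x_0)\ge e^{h_0/2}$. This contradicts the choice of $h_0$.
\end{proof}

The variety of all pairs $(f,x)$ is finite over $\Pc_d$ and is given by $n$ equations in $\Pc_d\times\C^n$. Hence each of its components has dimension $d-1$ and projects onto $\Pc_d$. By Lemma \ref{l:near}, the polynomials $z^d+a$ with large $|a|$ do not occur in $X^\flat$. It follows that $X^\flat$ and $X$ have pure dimension $d-2$. Call an irreducible component of $X$ or $X^\flat$ \emph{exact} if the points $x_i$ are distinct at its generic point. The hypersurface $\Per_n(\la)\subset\Pc_d$ is the union of the projections of the exact components.

\section{Escaping critical points}

Let $X^+\subset X$ be the open set on which $G(c_i)>d^nh_1$ for all $i\ge2$. On this set, the critical points $c_2,\dots,c_{d-1}$ and their images are called \emph{free}. By Lemma \ref{l:near}, the point $c_1$ lies in the $h_0$-piece of a point of the cycle. Therefore, for every $t\ge h_1$, the $t$-piece of $v_1$ contains a point of the cycle.

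\subsection{Types}
Write $i\sim_t l$ if $x_i$ and $x_l$ lie in the same $t$-piece. This equivalence relation on $\Z/n$ becomes finer as $t$ decreases. Also, $i\sim_{t/d}l$ implies $i+1\sim_t l+1$. Hence, if $\sim_t$ and $\sim_{t/d}$ coincide, then their classes are the cosets of a subgroup of $\Z/n$.

\begin{lemma}\label{l:type}
For a point of $X^+$, the following holds.
\begin{enumerate}
\item Suppose that $t\ge h_1$ is below the levels of all free critical values, and that $\sim_t$ coincides with $\sim_{t/d}$. Then $\sim_s$ coincides with $\sim_t$ for all $s\in[h_1,t]$.
\item Let $m$ be the lowest level of a free critical point. Then $\sim_s$ does not depend on $s\in[h_1,m/d^{n-1}]$, and its classes are the cosets of a subgroup $\Lambda\subset\Z/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By induction, it suffices to show that $\sim_{t/d}$ coincides with $\sim_{t/d^2}$ if $t/d\ge h_1$. Let $D_i$ be the $t$-piece of $x_i$, and let $D'_i$ be its $(t/d)$-piece. We need to check that the preimage of $D'_{i+1}$ under $f:D'_i\to D_{i+1}$ is connected.

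The piece $D'_i$ contains no free critical points. If $c_1\notin D'_i$, then our map is a homeomorphism. If $c_1\in D'_i$, then it has degree two and critical value $v_1$. The $(t/d)$-piece of $v_1$ contains a point of the cycle, and $D'_{i+1}$ is the only such piece in $D_{i+1}$. Thus $v_1\in D'_{i+1}$, and the preimage is again connected.

(2) A partition of $\Z/n$ can be strictly refined at most $n-1$ times. Hence (1) applies to $t=m/d^k$ for some $k$ with $0\le k\le n-1$.
\end{proof}

\begin{definition}[Type]
The subgroup $\Lambda$ from Lemma \ref{l:type} is the \emph{type} of the point of $X^+$. The point is \emph{primitive} if $\Lambda=\{0\}$.
\end{definition}

The type can be computed at any regular level in $(h_1,dh_1)$. Therefore, it is locally constant on $X^+$. For the same reason, on the set of primitive points, the index $i$ such that $c_1$ lies in the $h_1$-piece of $x_i$ is locally constant.

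\subsection{B\"ottcher coordinates as parameters}
Fix $N\ge1$. Let $W_N$ be the set of points $(u_2,\dots,u_{d-1})\in(\C^*)^{d-2}$ such that the numbers $t_i=d^{-N}\log|u_i|$ satisfy $t_i>d^nh_1$ and $d^Nt_i>\max_l t_l$. Let $X^+_N$ be the part of $X^+$ on which the free critical levels $t_i=G(c_i)$ satisfy these inequalities. Every point of $X^+$ belongs to $X_N^+$ for large $N$. Define
\[
\Psi:X^+_N\to W_N,\qquad \Psi=\bigl(B_f(f^N(c_2)),\dots,B_f(f^N(c_{d-1}))\bigr).
\]
The next lemma plays the role of the properness argument in \cite[Section 4]{BOSTV}.

\begin{lemma}\label{l:proper}
Let $H$ be an irreducible component of $X$. The restriction of $\Psi$ to $H\cap X^+_N$ is proper, open, and has finite fibers. Every path in $W_N$ has a lift to $H\cap X^+_N$ starting at any given preimage of its initial point.
\end{lemma}

\begin{proof}
The value of $\Psi$ determines the free critical levels, while $G(c_1)\le h_0$. Hence the preimage of a compact set is bounded. It is closed in $H$ by the continuity of $G$. Thus $\Psi$ is proper. Its fibers are compact analytic subsets of an affine space, so they are finite. Since $H$ has pure dimension $d-2$, the map is open. Finally, proper open maps with finite fibers lift paths \cite{Flo}.
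\end{proof}

We can now move one free critical value along a prescribed path in the dynamical plane. To simplify the notation, we give it the index $2$.

\begin{lemma}\label{l:move}
Consider a point of $H\cap X^+$ with polynomial $f$. Let $\ga:[0,1]\to\{a\le G\le b\}$ be a path with $\ga(0)=v_2$, where $a>b/d$ and $a>d^{n+1}h_1$. Suppose that $v_3,\dots,v_{d-1}$ are distinct and lie above the level $b/d$. Suppose also that the forward orbits of these points, and of the points $\ga(s)$, contain no critical points of $f$.

Then there is a path in $H\cap X^+$ starting at the given point, with polynomials $f_s$, and a continuous family of conformal conjugacies
\[
\chi_s:\{G_f>b/d\}\to\{G_{f_s}>b/d\}
\]
between $f$ and $f_s$. Moreover, $\chi_0=\mathrm{id}$, $\chi_s(\ga(s))=v_2(f_s)$, and $\chi_s(v_i)=v_i(f_s)$ for $i\ge3$.
\end{lemma}

\begin{proof}
Take $N$ large. By Lemma \ref{l:proper}, we can lift the path in $W_N$ along which $u_2=B_f(f^{N-1}(\ga(s)))$ and $u_3,\dots,u_{d-1}$ are constant. Near infinity, set $\chi_s=B_{f_s}^{-1}\circ B_f$.

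Suppose that $\chi_s$ is defined on $\{G_f>t\}$, where $t\ge b/d$. Let $y(s)$ be one of the points $f^k(\ga(s))$, $f^k(v_i)$ with $k\ge 0$ and $i\ge3$. Let $y'(s)$ be the corresponding point $f_s^k(v_2(f_s))$ or $f_s^k(v_i(f_s))$. We claim that $\chi_s(y(s))=y'(s)$ whenever $y(s)$ lies in the domain for all $s$. For large $k$ this holds by the definition of $\Psi$. If it holds for $k+1$, then $\chi_s(y(s))$ and $y'(s)$ are continuous functions of $s$ that agree at $s=0$ and have the same $f_s$-image. The first of them is never a critical point of $f_s$. Hence they coincide, and the claim follows by downward induction.

Now suppose that $t>b/d$, and put $t'=\max(t,b)/d$. The only critical values of $f_s$ above the level $dt'$ are among the points $v_i(f_s)$ with $i\ge3$. By the claim, $\chi_s$ matches them with the corresponding critical values of $f$. Therefore, the homotopy $\chi_s\circ f$ on $\{G_f>t'\}$ lifts under $f_s$ to a homotopy starting at the identity. The lift consists of conformal isomorphisms onto $\{G_{f_s}>t'\}$ that extend $\chi_s$. After finitely many steps we reach $t=b/d$.
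\end{proof}

We refer to this operation as \emph{moving $v_2$ along $\ga$}, and we use $\chi_s$ to identify the dynamical planes above the level $b/d$. This identifies the $t$-pieces for all $t\ge b/d$. By continuity, the points of the cycle stay in the corresponding pieces.

\section{Primitive points}

In this section we show that every exact component contains primitive points arbitrarily far from the origin. First we choose a convenient way of going to infinity.

\begin{lemma}\label{l:curve}
Let $H$ be an irreducible component of $X$, and let $H^\circ\subset H$ be a non-empty Zariski open set. There is an irreducible algebraic curve $C\subset H$ that meets $H^\circ$ and has the following property. Along each end of $C$ we have $T\to\infty$, one critical point has level at most $h_0$, and the images of the other critical points have level $\log T+O(1)$.
\end{lemma}

\begin{proof}
The map $v=(v_1,\dots,v_{d-1})$ is finite, so $v(H)$ is a hypersurface. Choose $p\in H^\circ$ such that at most one coordinate of $v(p)$ vanishes. Let $\Pi$ be a generic two-dimensional linear subspace containing $v(p)$. Then no non-zero vector of $\Pi$ has two vanishing coordinates. The set $H\cap v^{-1}(\Pi)$ is given in $H$ by $d-3$ equations, hence it contains an irreducible curve $C$ through $p$.

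Along an end of $C$ we have $T\to\infty$, and all but at most one of the numbers $|v_i|$ are comparable to $T$. By \eqref{e:green}, the corresponding critical values have level $\log T+O(1)$. By Lemma \ref{l:near}, there is a remaining critical point, and its level is at most $h_0$.
\end{proof}

Thus each end of $C$ lies in $X^+$ after a renumbering of the critical points, and so it has a type. To control the types we use the differences $x_i-x_l$. They are familiar as a source of dynamical units \cite{MS}.

\begin{theorem}\label{t:prim}
Suppose that $n\ge2$ and that $H$ is exact. Let $C$ be a curve from Lemma \ref{l:curve} on which the points $x_i$ are generically distinct. Then some end of $C$ is primitive.
\end{theorem}

\begin{proof}
Consider the function
\[
U=\sum_{i\ne l}\Bigl(1-\cos\frac{2\pi(i-l)}{n}\Bigr)\log|x_i-x_l|,\qquad i,l\in\Z/n .
\]
All the coefficients are positive. Hence $U$ is subharmonic on the normalization of $C$, and it is not identically $-\infty$. By the maximum principle, it suffices to prove that $U\to-\infty$ along every end of type $\Lambda\ne\{0\}$.

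Let $e$ be the number of cosets of $\Lambda$, and let $m$ be the lowest free critical level. Fix $k\ge n$ with $(2/d)^k\le1/(4n)$, and put $t=m/d^k$. Then $t\to\infty$ along the end. For each coset $a$, choose a point $y_a$ of the cycle with index in $a$. Let $D_a$ be the component of $\{G<t\}$ containing $y_a$, and set $r_a=r(D_a,y_a)$. By Lemma \ref{l:type}, the domains $D_a$ are disjoint, and all points $x_i$ with $i\in a$ lie in one component of $\{G<t/2\}$.

Below the level $m$ the only critical point is $c_1$. Hence $\mu(D_a)\le(2/d)^k\le1/(4n)$. By Lemma \ref{l:mod} and the theorems of Gr\"otzsch and Koebe,
\[
|x_i-y_a|=O(r_ae^{-2nt})\quad(i\in a),\qquad |y_a-y_b|\ge r_a/4\quad(b\ne a).
\]
Set $w(a,b)=\log|y_a-y_b|$ for $a\ne b$, and $w(a,a)=\log r_a-2nt$. Then
\[
\log|x_i-x_l|\le w(a,b)+O(1)\qquad(i\in a,\ l\in b).
\]
Since $\Lambda\ne\{0\}$, the sum of $\cos(2\pi(i-l)/n)$ over $i\in a$ vanishes for every $l$. The coefficient $1-\cos(2\pi(i-l)/n)$ is zero for $i=l$, so we may include these terms in the sum. We obtain
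\[
U\le(n/e)^2\sum_{a,b}w(a,b)+O(1).
\]

It remains to use the classical energy estimate for disjoint domains. Let $\nu_a$ be the harmonic measure of $D_a$ seen from $y_a$. The integral $\iint\log|z-z'|\,d\nu_a\,d\nu_b$ equals $\log|y_a-y_b|$ if $a\ne b$, and $\log r_a$ if $a=b$. The measure $\sum\nu_a$ has mass $e$ and is supported on the set $\{G\le t\}$, whose capacity is $\exp t$. Hence the sum of all these integrals is at most $e^2t$, where $e$ is still the number of cosets. Therefore,
\[
\sum_{a,b}w(a,b)\le e^2t-2net\le-t .
\]
Thus $U\to-\infty$.
\end{proof}

\section{Itineraries}

From now on we assume that $n\ge2$, unless stated otherwise.

\begin{definition}[High points and itineraries]\label{d:high}
A primitive point of $X^+$ is \emph{high} if $c_1$ lies in the $h_1$-piece of $x_0$, the free critical values are distinct, and their levels belong to an interval $(t_0,b)$ with
\[
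b<dt_0,\qquad t_0>2^{nd+1}d^{n+1}h_1 .
\]
In this case $U_0=\{G\le t_0\}$ is a disk whose only critical value is $v_1$. Its preimage consists of a disk $V_0\ni c_1$, on which $f$ has degree two, and of $d-2$ disks $V_1,\dots,V_{d-2}$, on which $f$ has degree one. The \emph{itinerary} $\om=(\om_i)_{i\in\Z/n}$ is defined by $x_i\in V_{\om_i}$.
\end{definition}

Note that $\om_0=0$. The numbering of $V_1,\dots,V_{d-2}$ is arbitrary.

\begin{lemma}\label{l:arc}
Consider a high point and two distinct disks $V_y$, $V_{y'}$. There is a simple arc in $\{t_0\le G\le b\}$ from a free critical value to $\partial U_0$ whose two lifts starting at the critical point end on $V_y$ and $V_{y'}$. The arc avoids the other critical values and meets $U_0$ only at its endpoint.
\end{lemma}

\begin{proof}
The polynomial $f-v_1$ has a double root in $V_0$ and one simple root in each of the other disks. Move these $d-1$ roots without collisions until the two roots from $V_y$ and $V_{y'}$ are very close to each other, while the other mutual distances are not small. A generic such motion keeps the $d-2$ non-zero critical values distinct. At the end, one of them is much closer to $0$ than the others. The lifts of the segment from it to $0$ join the critical point to the two chosen roots.

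Carry this segment back by an isotopy of the plane that follows the critical values. We obtain a simple arc from a free critical value of $f$ to $v_1$, whose lifts end in $V_y$ and $V_{y'}$. Since $v_1$ is the only critical value in $U_0$, an isotopy fixing all critical values makes the arc cross $\partial U_0$ once and places it in $\{G\le b\}$. Discard the part inside $U_0$.
\end{proof}

We would like to replace one letter $\om_j$ by another letter $y$. The following definition describes the only obstacle that we will meet.

\begin{definition}[Blocked letters]
A letter $y\ne\om_j$ is \emph{blocked at $j$} if there is a subgroup $\Lambda\ne\{0\}$ of $\Z/n$ such that $\om(j+\Lambda)=\{\om_j,y\}$ and $\om$ is constant on every other coset of $\Lambda$.
\end{definition}

\begin{lemma}\label{l:blocked}
At most one letter is blocked at $j$. If $\om_0$ is the only zero in $\om$, and $j\ne0$, then no letter $y\ne0$ is blocked at $j$.
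\end{lemma}

\begin{proof}
Suppose that $y\ne y'$ are blocked, with subgroups $\Lambda$ and $\Lambda'$. Choose $a\in\Lambda$ and $a'\in\Lambda'$ with $\om_{j+a}=y$ and $\om_{j+a'}=y'$. Since $y\notin\{\om_j,y'\}$, the index $j+a$ is not in $j+\Lambda'$. Hence $\om$ is constant on $j+a+\Lambda'$, and $\om_{j+a+a'}=y$. By symmetry, $\om_{j+a+a'}=y'$, a contradiction.

In the second claim, the coset $\Lambda$ carries both a zero and a non-zero letter. Thus $\om$ is not constant on it, and $\om(\Lambda)\ne\{\om_j,y\}$.
\end{proof}

The next theorem is the main step of the proof.

\begin{theorem}\label{t:letter}
Let $H$ be an irreducible component of $X$ containing a high point with itinerary $\om$. Suppose that $j\ne0$ and that $y\ne\om_j$ is not blocked at $j$. Then $H$ contains a high point with the same free critical levels whose itinerary is obtained from $\om$ by replacing $\om_j$ with $y$.
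\end{theorem}

\begin{proof}
We use Lemma \ref{l:move} several times. The resulting path stays in $H\cap X^+$. Hence all its points are primitive, and $c_1$ stays in the $h_1$-piece of $x_0$. Set $t_s=t_0/2^s$. Decreasing $t_0$ slightly, we may assume that all levels $t_s$ with $s\le nd$ are regular.

\smallskip
\emph{Step 1: cuts and sheets.}
Take the arc $\ga_0$ that Lemma \ref{l:arc} provides for $V_{\om_j}$ and $V_y$. Call its critical value $v_2$. Join the free critical values to infinity by disjoint arcs in $\{G>t_0\}$ that meet $\ga_0$ only at $v_2$. We call these arcs \emph{cuts}. Their complement is simply connected and contains only one critical value, namely $v_1$. The preimage of this complement has $d-1$ components, which we call \emph{sheets}. Each sheet contains one disk $V_k$ and receives the label $k$. The two sheets that meet at $c_2$ have labels $\om_j$ and $y$.

When $v_2$ moves along a simple arc, we extend its cut along that arc, or shorten the cut if $v_2$ moves back along it. The cuts never meet $v_1$ or the cycle. Hence the labeled sheets vary continuously, each $x_i$ stays in the sheet $\om_i$, and the labels of the two sheets at $c_2$ do not change.

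\smallskip
\emph{Step 2: descent.}
We construct polynomials $f_0,\dots,f_{nd}$ with the following properties, where $D_s$ denotes the $t_s$-piece of $x_{j+1}$ for $f_s$.
\begin{enumerate}
\item[(a)] The piece $D_s$ is a smooth disk, $v_2\in\partial D_s$, and the cuts meet $\{G\le t_s\}$ only at $v_2$.
\item[(b)] The component of $f_s^{-1}(D_s)$ containing $c_2$ also contains $x_j$.
\end{enumerate}
The component in (b) consists of two closed disks that touch at $c_2$. Denote by $E_s$ the one containing $x_j$. It lies, except for the preimages of $v_2$, in the sheet $\om_j$. The other one lies, in the same sense, in the sheet $y$.

To get $f_0$, move $v_2$ along $\ga_0$. Suppose that $f_s$ has been constructed. Its level $t_{s+1}$ is regular, since $c_2$ lies at the level $t_s/d<t_{s+1}$. Let $D\subset D_s$ be the $t_{s+1}$-piece of $x_{j+1}$. Choose a simple arc $\ga_{s+1}$ from $v_2$ to $\partial D$ whose interior lies in $D_s\cap\{t_{s+1}<G<t_s\}$. We require that it avoid the finitely many precritical points of this region. We also require that its lift from $c_2$ into $E_s$ end on the component of $E_s\cap f_s^{-1}(D)$ containing $x_j$.

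The last requirement can be met. Indeed, the map $f_s:E_s\to D_s$ has degree one or two. If the degree is one, or if $v_1\in D$, then $E_s\cap f_s^{-1}(D)$ is connected, and any arc will do. Otherwise $v_1$ lies in another $t_{s+1}$-piece inside $D_s$, and there are two components. Two arcs that together enclose this piece have lifts ending on different components.

Move $v_2$ along $\ga_{s+1}$ to obtain $f_{s+1}$. Property (a) is clear. During the motion, the lift of the remaining part of $\ga_{s+1}$ keeps joining $c_2$ to the component of the preimage of $D$ that contains $x_j$. This gives (b). The polynomial $f_s$ and all the later ones are identified above the level $t_s/d$.

\smallskip
\emph{Step 3: the point $x_{j+1}$ gets isolated.}
Consider the relations $\sim_t$ of $f_{nd}$ for $t=t_0,t_d,\dots,t_{nd}$. Two consecutive ones coincide. Since $2^d\ge d$, there is an $s$ such that $\sim_{t_s}$ coincides with $\sim_{t_s/d}$. The same is then true for $f_s$. We stop the descent at $f_s$. The classes of the two relations are the cosets of a subgroup $\Lambda$. We claim that $\Lambda=\{0\}$.

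Assume the contrary. If $i\notin j+\Lambda$, then the $t_s$-piece of $x_{i+1}$ is a disk disjoint from the cuts. The points of the cycle indexed by $i+\Lambda$ lie in one component of its preimage. This component is a closed disk inside one sheet, so $\om$ is constant on $i+\Lambda$. The points indexed by $j+\Lambda$ lie in the two touching disks from (b). Hence $\om(j+\Lambda)\subset\{\om_j,y\}$. Since $y$ is not blocked, it does not occur, and all these points lie in $E_s$.

Thus every coset of $\Lambda$ lies in one component of the open set $\{G<t_s/d\}$. For $t$ slightly less than $t_s$, it follows that both $\sim_t$ and $\sim_{t/d}$ are given by $\Lambda$. Such a level $t$ is below all free critical values. By Lemma \ref{l:type}, the type of our point is $\Lambda$. This contradicts primitivity and proves the claim.

So $x_{j+1}$ is the only point of the cycle in $D_s$. The $t_s$-piece of $v_1$ contains $x_1$, and $j\ne0$. Therefore, $v_1\notin D_s$.

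\smallskip
\emph{Step 4: one turn.}
Move $v_2$ once around $\partial D_s$. The disk containing $x_j$ keeps touching $c_2$, and we still call it $E_s$. Let $\Gamma$ be the cut of $v_2$ before the turn. Shortly before the turn is complete, the starting point and $v_2$ divide $\partial D_s$ into a long arc $\alpha$, already traversed, and a short arc $\beta$. With respect to the cut $\Gamma\cup\alpha$, the labels of the points $x_i$ are still $\om_i$. Let us compute them with respect to the cut $\Gamma\cup\beta$, which tends to $\Gamma$ at the end of the turn.

Let $O$ be the complement of $D_s$, $\Gamma$ and the other cuts. For either system of cuts, each sheet contains exactly one component of the preimage of $O$. We label these components by the first system, and use them to label the sheets of the second. For $i\ne j$ we have $x_{i+1}\in O$, so the label of $x_i$ is the same for both systems.

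Near $c_2$, the preimage of $\partial D_s$ bounds four sectors. Two opposite sectors map into $D_s$, and one of them lies in $E_s$. The other two map into $O$, and have labels $\om_j$ and $y$. In the first system, $E_s$ is joined to one of the latter sectors across the lift of $\beta$. In the second system, it is joined to the other one across the lift of $\alpha$. Hence the label of $x_j$ changes from $\om_j$ to $y$.

\smallskip
\emph{Step 5: ascent.}
After the turn, the polynomial is identified with $f_s$ above the level $t_s/d$, and the cut of $v_2$ is $\Gamma$ again. The region above this level contains $\ga_s$. Move $v_2$ back along $\ga_s$. If $s\ge1$, then the result is identified with $f_{s-1}$ above the level $t_{s-1}/d$, so we can move $v_2$ back along $\ga_{s-1}$, and so on. The labels do not change during the ascent. After moving back along $\ga_0$, we obtain the required high point.
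\end{proof}

\begin{corollary}\label{c:word}
If an irreducible component of $X$ contains a high point, then it contains a high point with the same free critical levels and with itinerary $(0,1,1,\dots,1)$.
\end{corollary}

\begin{proof}
Suppose that $\om_j=0$ for some $j\ne0$. There are $d-2\ge2$ non-zero letters. By Lemma \ref{l:blocked}, one of them is not blocked at $j$, and Theorem \ref{t:letter} reduces the number of zeros. Thus we may assume that $\om_0$ is the only zero. By the second claim of Lemma \ref{l:blocked}, we can now replace the other letters with $1$, one at a time.
\end{proof}

\section{The structure of $\Per_n(\la)$}

\subsection{Polynomials}
We first describe the end of $X^\flat$ that corresponds to the itinerary $(0,1,\dots,1)$. Let $\Bc$ be the space of pairs $(P,r)$, where $P(\zeta)=(\zeta-c)^2q(\zeta)$ is monic and centered of degree $d$, the roots of $q$ are simple and different from $c$, and $r$ is a root of $q$. Ordering the roots, we see that $\Bc$ is a finite free quotient of the complement of finitely many hyperplanes in $\C^{d-2}$. Hence $\Bc$ is a connected complex manifold.

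For $(P,r)\in\Bc$ and $R\in\C^*$, put $\eps=R^{1-d}$ and
\begin{equation}\label{e:chart}
f(z)=Rw+R^dP(z/R),\qquad x_i=R\xi_i,\qquad \xi_0=c+\eps u .
\end{equation}
Then $(f,x)\in X^\flat$ if and only if
\begin{equation}\label{e:system}
\begin{aligned}
&\xi_1=w+\eps u^2q(\xi_0),\\
&P(\xi_i)=\eps(\xi_{i+1}-w)\qquad(1\le i\le n-1),\\
&u\bigl(2q(\xi_0)+\eps uq'(\xi_0)\bigr)\prod_{i=1}^{n-1}P'(\xi_i)=\la\eps^{n-1}.
\end{aligned}
\end{equation}
For $\eps=0$, this system has the solution $w=\xi_1=\dots=\xi_{n-1}=r$, $u=0$. At this solution, its Jacobian with respect to $(w,\xi_1,\dots,\xi_{n-1},u)$ is invertible, because $P'(r)\ne0$ and $q(c)\ne0$. By the implicit function theorem, the solution extends uniquely and holomorphically to all $(P,r,1/R)$ in a connected neighborhood $\Nc$ of $\Bc\times\{0\}$ in $\Bc\times\C$. We take $\Nc$ so small that the Jacobian remains invertible and that $\xi_0\ne\xi_i$ for $i\ne0$.

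The part of $\Nc$ where $1/R\ne0$ is connected. Call the pairs $(f,x)$ obtained from it \emph{standard}. Their cycles have exact period $n$.

\begin{lemma}\label{l:standard}
At a standard pair, the $n+1$ equations $f(x_i)=x_{i+1}$, $\rho=\la$ have independent differentials. All standard pairs lie on the same irreducible component $\Sc$ of $X^\flat$, and on no other component.
\end{lemma}

\begin{proof}
For $\eps\ne0$, the system \eqref{e:system} is obtained from these equations by invertible changes of variables and by rescaling. This proves the first claim. Hence standard pairs are smooth points of $X^\flat$. Since they form a connected set, the second claim follows.
\end{proof}

\begin{theorem}\label{t:main}
For $d\ge4$, $n\ge1$ and $\la\in\C$, the hypersurface $\Per_n(\la)\subset\Pc_d$ is irreducible. Moreover, for $n\ge2$, every exact component of $X^\flat$ is obtained from $\Sc$ by a cyclic shift of the points $x_i$.
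\end{theorem}

\begin{proof}
If $n=1$, then $\Per_1(\la)$ is obtained by centering the polynomials $z^d+a_{d-1}z^{d-1}+\dots+a_2z^2+\la z$. Hence it is irreducible. Let $n\ge2$. It suffices to prove the second claim.

Take an exact component of $X^\flat$ and a component $H$ of $X$ lying over it. By Theorem \ref{t:prim}, after renumbering the critical points and shifting the cycle, $H$ contains a sequence of primitive points with the following properties. We have $T\to\infty$, the free critical values have level $\log T+O(1)$, and $c_1$ lies in the $h_1$-piece of $x_0$. Since $\Psi$ is open on $H$, a small perturbation in $H$ makes the free critical values distinct. For large $T$ these points are high, with $t_0=0.9\log T$ and $b=1.1\log T$.

By Corollary \ref{c:word}, we may assume that their itinerary is $(0,1,\dots,1)$. By \eqref{e:green}, the free critical values still have modulus comparable to $T$, while $v_1=O(T^{1/d})$. Write these points in the form \eqref{e:chart} with $R=T^{1/d}$, $w=v_1/R$ and $c=c_1/R$. Let $r$ be the root of $P$ for which $Rr\in V_1$.

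The polynomials $P$ are bounded, and their non-zero critical values stay away from $0$. Passing to a subsequence, we may assume that $(P,r)$ converges in $\Bc$. The disk $U_0$ has diameter $o(T)$. Hence the rescaled disks $V_k/R$ shrink to the roots of the limit polynomial. Thus $\xi_0-c\to0$, and $\xi_i-r\to0$ for $i\ne0$.

The equation $\prod_{i=0}^{n-1}P'(\xi_i)=\la\eps^n$ now gives $\xi_0-c=O(\eps^n)$, so $u\to0$. By the first equation of \eqref{e:system}, we have $w-r\to0$. By the uniqueness in the implicit function theorem, our pairs are standard for large $T$. Lemma \ref{l:standard} shows that $H$ lies over $\Sc$.
\end{proof}

As an application, we can count the components of the discriminant of $f^n(z)-z$.

\begin{corollary}
Let $d\ge4$ and $n\ge1$. The set of $f\in\Pc_d$ for which $f^n$ has a multiple fixed point has exactly $\sum_{k|n}k$ irreducible components. They are the hypersurfaces $\Per_m(\zeta)$ with $m|n$ and $\zeta^{n/m}=1$.
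\end{corollary}

\begin{proof}
The set is the union of these hypersurfaces, and they are irreducible by Theorem \ref{t:main}. By Lemma \ref{l:curve}, each of them has a non-empty open subset on which only one critical point has a bounded orbit. Such a polynomial has at most one parabolic cycle. Hence the hypersurfaces are distinct.
\end{proof}

\subsection{Rational maps}
View $\Rat_d$ as an open subset of the projective space $\mathbb P^{2d+1}$ of pairs $[P:Q]$ of polynomials of degree at most $d$. The passage from polynomials to rational maps is based on the following estimate.

\begin{lemma}\label{l:far}
Let $P_0$ be a polynomial of degree $d$ with simple roots. As $f\in\Rat_d$ tends to $[P_0:0]$, the multipliers of all cycles of $f$ of period $n\ge2$ tend to infinity.
\end{lemma}

\begin{proof}
Write $f=P/Q$, where $P\to P_0$ and the coefficients of $Q$ have modulus at most $\delta\to0$. Let $\Delta$ be a union of small closed disks around the roots of $P_0$, on which $P_0'\ne0$. Outside $\Delta$, the modulus of $f$ is at least a constant multiple of $1/\delta$. Hence $f$ maps the complement of $\Delta$ compactly into a round disk around $\infty$ disjoint from $\Delta$. By the Schwarz lemma, every orbit that leaves $\Delta$ converges to a fixed point. Thus a cycle of period $n\ge2$ lies in $\Delta$. At its points, the modulus of $f'=(P'-fQ')/Q$ is at least a constant multiple of $1/\delta$.
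\end{proof}

\begin{theorem}\label{t:rat}
For $d\ge4$, $n\ge1$ and $\la\in\C$, the hypersurface $\Per_n(\la)\subset\Rat_d$ is irreducible.
\end{theorem}

\begin{proof}
If $n=1$, then $\Per_1(\la)$ consists of the conjugates of the maps with $f(0)=0$ and $f'(0)=\la$. These maps form an open subset of a linear subspace, and the claim follows. Let $n\ge2$.

Consider the closure, in $\Rat_d\times(\mathbb P^1)^n$, of the set of pairs $(f,x)$ in which $x$ is a cycle of exact period $n$ and multiplier $\la$. It is finite over $\Rat_d$. Arguing as in Section 2, with Lemma \ref{l:far} in place of Lemma \ref{l:near}, we see that it has pure dimension $2d$. Let $\widetilde Z$ be one of its irreducible components, and let $Z\subset\Rat_d$ be the projection of $\widetilde Z$.

We claim that $Z$ contains a polynomial. Let $F$ be an irreducible form defining the closure of $Z$ in $\mathbb P^{2d+1}$. The group $\mathrm{SL}_2(\C)$ is connected and has no non-trivial characters. Hence $Z$ and $F$ are invariant under its action by conjugation. Restrict $F$ to the pairs $(P,Q)$ in which $Q=b$ is a constant, and let $a$ be the coefficient of $z^d$ in $P$. If $Z$ contains no polynomial, then this restriction vanishes only where $ab=0$. So it is a non-zero multiple of $a^kb^l$, where $k+l=\deg F>0$. The diagonal subgroup of $\mathrm{SL}_2(\C)$ acts by $(a,b)\mapsto(s^{d-1}a,s^{1-d}b)$, which forces $k=l$. On the other hand, $F(P_0,0)\ne0$ by Lemma \ref{l:far}, so $l=0$. This contradiction proves the claim.

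By the invariance under conjugation, $\widetilde Z$ contains a pair $(f,x)$ with $f\in\Pc_d$. In any such pair $x_0\ne\infty$, since an attracting fixed point is not a limit of cycles of period $n\ge2$. The submanifold $\Pc_d$ has codimension $d+2$ in $\Rat_d$. Hence the part of $\widetilde Z$ over $\Pc_d$ has dimension at least $d-2$. Thus it contains an irreducible component $Y$ of $X^\flat$.

Let us show that $Y$ is exact. Suppose not. Then at each point of $Y$ a cycle of exact period $n$ collapses onto a cycle of some period $m<n$. In this case $\la=1$, and the limit cycle is parabolic with a multiplier of order $k=n/m\ge2$. At each point of the limit cycle, $k$ multiple fixed points of the $n$-th iterate merge. Therefore, the multiplicity of this point as a fixed point of $f^n$ is at least $2k$. By the Leau--Fatou flower theorem, it equals $\nu k+1$, where $\nu$ is the number of cycles of attracting petals. Hence $\nu\ge2$, and two critical points have bounded orbits. This contradicts Lemma \ref{l:curve}.

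By Theorem \ref{t:main}, a cyclic shift of $\widetilde Z$ contains all standard pairs. By Lemma \ref{l:standard}, the equations $f(x_i)=x_{i+1}$, $\rho=\la$ have independent differentials at a standard pair. This remains true when $f$ varies in $\Rat_d$. Hence only one irreducible component passes through such a pair. Thus $\widetilde Z$ is unique up to a cyclic shift, and $Z=\Per_n(\la)$.
\end{proof}

\begin{thebibliography}{BOSTV}

\bibitem[Ahl]{Ahl} L. Ahlfors, \emph{Conformal invariants}, McGraw-Hill, 1973.

\bibitem[AK]{AK} M. Arfeux, J. Kiwi, \emph{Irreducibility of periodic curves in cubic polynomial moduli space}, Proc. London Math. Soc. \textbf{127} (2023); arXiv:2012.14945.

\bibitem[BG]{BG} A. Belova, I. Gorbovickis, \emph{Critical points of the multiplier map for the quadratic family}, Exp. Math. \textbf{31} (2022).

\bibitem[BDK]{BDK} P. Blanchard, R. Devaney, L. Keen, \emph{The dynamics of complex polynomials and automorphisms of the shift}, Invent. Math. \textbf{104} (1991), 545--580.

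\bibitem[BOSTV]{BOSTV} A. Blokh, L. Oversteegen, N. Selinger, V. Timorin, S. Vejandla, \emph{Symmetric cubic polynomials}, arXiv:2305.07925.

\bibitem[Bou]{Bou} T. Bousch, \emph{Sur quelques probl\`emes de dynamique holomorphe}, thesis, Universit\'e Paris-Sud, 1992.

\bibitem[BH1]{BH1} B. Branner, J. Hubbard, \emph{The iteration of cubic polynomials. Part I}, Acta Math. \textbf{160} (1988), 143--206.

\bibitem[BH2]{BH2} B. Branner, J. Hubbard, \emph{The iteration of cubic polynomials. Part II}, Acta Math. \textbf{169} (1992), 229--325.

\bibitem[BEK]{BEK} X. Buff, A. Epstein, S. Koch, \emph{Rational maps with a preperiodic critical point}, arXiv:1806.11221.

\bibitem[BT]{BT} X. Buff, Tan Lei, \emph{The quadratic dynatomic curves are smooth and irreducible}, in: Frontiers in Complex Dynamics, Princeton Univ. Press, 2014.

\bibitem[DP]{DP} L. DeMarco, K. Pilgrim, \emph{Polynomial basins of infinity}, Geom. Funct. Anal. \textbf{21} (2011); arXiv:0908.0380.

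\bibitem[DH]{DH} A. Douady, J. Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes}, Publ. Math. d'Orsay, 1984--85.

\bibitem[Flo]{Flo} E. Floyd, \emph{Some characterizations of interior maps}, Ann. of Math. \textbf{51} (1950), 571--575.

\bibitem[LS]{LS} E. Lau, D. Schleicher, \emph{Internal addresses in the Mandelbrot set and irreducibility of polynomials}, Stony Brook IMS preprint, 1994.

\bibitem[Mil92]{Mil92} J. Milnor, \emph{Remarks on iterated cubic maps}, Exp. Math. \textbf{1} (1992), 5--24.

\bibitem[Mil93]{Mil93} J. Milnor, \emph{Geometry and dynamics of quadratic rational maps}, Exp. Math. \textbf{2} (1993), 37--83.

\bibitem[Mil06]{Mil06} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton Univ. Press, 2006.

\bibitem[Mil09]{Mil09} J. Milnor, \emph{Cubic polynomial maps with periodic critical orbit, Part I}, in: Complex Dynamics: Families and Friends, A K Peters, 2009.

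\bibitem[Mor]{Mor} P. Morton, \emph{On certain algebraic curves related to polynomial maps}, Compositio Math. \textbf{103} (1996), 319--350.

\bibitem[MS]{MS} P. Morton, J. Silverman, \emph{Periodic points, multiplicities, and dynamical units}, J. Reine Angew. Math. \textbf{461} (1995), 81--122.

\bibitem[Ran]{Ran} T. Ransford, \emph{Potential theory in the complex plane}, Cambridge Univ. Press, 1995.

\end{thebibliography}

\end{document}
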